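\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\jw}[1]{f^{(#1)}}

\begin{document}

\title{A curvature obstruction for principal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Triple point obstructions constrain the dimensions of the vertices just past the first branch point of a principal graph. We show that these dimensions can force the whole graph to be finite. If they are close enough to being equal, then the subfactor has finite depth, with a bound which is linear in the index and in the supertransitivity. This holds at every index and for branch points of any valence, and the threshold is attained by the orthogonal groups. We prove a similar bound for every $2$-supertransitive subfactor with a $1$-valent vertex one past the branch, which is the setting of Snyder's triple point obstruction. The proof is a Bonnet--Myers argument, in which low weight vectors couple two random walks on the principal graph and Wenzl's relation makes the curvature positive.
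\end{abstract}

\maketitle

\section{Introduction}

To classify subfactors one builds candidate principal graphs one depth at a time and discards those which fail an obstruction \cite{Haa94,MPPS12,AMP15}. Nothing guarantees that this process stops. A candidate may survive to every depth that has been examined, and it then stands for infinitely many graphs, finite and infinite. Such families, called weeds, are the main difficulty in the subject, and they have been removed one by one using upper bounds on the index.

The most effective local tools are the triple point obstructions of Ocneanu \cite{Haa94}, Jones \cite{Jon12}, Snyder \cite{Sny13} and Penneys \cite{Pen15}. They give equations relating the dimensions near the first branch point to a rotational eigenvalue, but when the equations hold they do not say how the graph continues. Popa's stability theorem \cite{Pop95,BP14} does deduce finite depth from local information, but only once both graphs have stopped branching and merging at some depth. In this paper we deduce finite depth from the first branch point alone, with no upper bound on the index and no assumption on the rest of the graph.

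The following notation is in force throughout. We consider an irreducible subfactor of finite index $\delta^2\geq 4$ whose planar algebra $P$ is not Temperley--Lieb. Its principal graphs are $\Gamma$ and $\Gamma'$, the dimension of a vertex $v$ is $d_v$, and $[k]$ denotes the quantum numbers with $[2]=\delta$. Let $n\geq 2$ be the least integer with $P_{n,\pm}\neq TL_{n,\pm}$. Thus the subfactor is $(n-1)$-supertransitive, and both graphs first branch at depth $n-1$. For a vertex $Y$ of $\Gamma$ at depth $n$, let $m_Y$ be the number of edges joining it to the branch point. The number $a=\sum_Y m_Y^2-1$ is the codimension of $TL_{n,\pm}$ in $P_{n,\pm}$, so it is the same for both graphs. We define the \emph{imbalance} of $\Gamma$ to be
$$b(\Gamma)=\frac1a\left([n+1]\sum_Y\frac{m_Y^3}{d_Y}-(a+1)^2\right),$$
and similarly for $\Gamma'$. Since $\sum_Y m_Yd_Y=[n+1]$, the Cauchy--Schwarz inequality shows that $b(\Gamma)\geq0$, with equality exactly when $d_Y/m_Y$ is independent of $Y$. At a triple point $b(\Gamma)=r+r^{-1}-2$, where $r$ is the ratio of the two dimensions at depth $n$. This is the quantity computed by the obstruction we start from.

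\begin{thm}[Snyder \cite{Sny13}]\label{snyder}
Suppose that the graphs begin with a triple point, that $n$ is even, and that $\Gamma'$ has a $1$-valent vertex at depth $n$. If $\lambda$ is the rotational eigenvalue on the complement of Temperley--Lieb in $P_{n,+}$, then
$$b(\Gamma)=\frac{\lambda+\lambda^{-1}+2}{[n][n+2]}.$$
\end{thm}

In particular the imbalance is very small. Our main result is that small imbalance forces finite depth, for any $n$ and any kind of branch point.

\begin{thm}\label{both}
Let $\beta=\frac18\delta(\delta+2)\bigl(b(\Gamma)+b(\Gamma')\bigr)$. If $\beta<1$, then the subfactor has finite depth, and
$$\depth(\Gamma)\leq\frac{(n-1)(\delta^2+4)}{1-\beta}.$$
\end{thm}

The threshold is sharp, since the vector representation of $O(N)$ gives an infinite depth subfactor with $\beta=1$ for every $N\geq2$. For $2$-supertransitive subfactors it is enough to know one of the two graphs.

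\begin{thm}\label{one}
Suppose that $n\geq3$, and let $\beta=(\delta^2-1)\,b(\Gamma)$. If $\beta<1$, then the subfactor has finite depth, and
$$\depth(\Gamma)\leq\frac{2(n-2)(\delta^2-1)}{1-\beta}+1.$$
\end{thm}

The third theorem has a purely combinatorial hypothesis, namely that of Theorem \ref{snyder} without the restriction to triple points.

\begin{thm}\label{leaf}
Suppose that $n\geq3$ and that $\Gamma'$ has a $1$-valent vertex at depth $n$. Then the subfactor has finite depth, and
$$\depth(\Gamma)\leq 2(n-2)\delta^2+1.$$
\end{thm}

The subfactors $S_{N-1}\subset S_N$ show that this bound has the right order of growth in the index. The theorems dispose of large classes of weeds at once.

\begin{cor}\label{weeds}
Suppose that one of the following holds.
\begin{enumerate}
\item $n\geq3$ and one of the graphs has a $1$-valent vertex at depth $n$.
\item $n\geq3$, the index is greater than $4$, and the annular multiplicities begin $*10$.
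\item $n$ is even and $\Gamma$ has exactly two vertices at depth $n$, which are dual to each other and have $m_Y=1$.
\end{enumerate}
Then the subfactor has finite depth. For each $n$ and $D$, only finitely many pairs of principal graphs arise from such subfactors with index at most $D$.
\end{cor}

These results do not bound $n$, and they say nothing when both graphs have large imbalance and neither has a $1$-valent vertex at depth $n$. The examples at the end of the paper show that for $n=2$ and $n=3$ there really are infinite depth subfactors of this kind.

The argument is modelled on Ollivier's discrete Bonnet--Myers theorem \cite{Oll09}, which bounds the diameter of a space when random walks started at nearby points can be coupled so as to approach each other. Short cycles are also used to bound the diameter of a distance-regular graph in \cite{Ter83,Iva83}. Evaluating low weight vectors on loops of the principal graph in order to obtain obstructions goes back to \cite{IJMS12,Mor14}. The unitarity of the rotated projection in Section \ref{sec:leaf} is the fact which determines a row of the branch matrix in \cite{MPPS12,Sny13}.

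\section{Background}

We use subfactor planar algebras and their bimodules freely, and refer to \cite{Jon12} for definitions. The trace $\Tr$ is unnormalized, so that the Jones--Wenzl projection $\jw k$ has trace $[k+1]$. The inner product is $\langle x,y\rangle=\Tr(x^*y)$, and rotations are unitary for it. We write $\overline R$ for the rotation of a box $R$ by $180$ degrees, and $E_1$ for the unnormalized cup-cap on the first two strands. We will use that $[k]/[k+1]$ increases with $k$, which follows from $[k+1]^2-[k][k+2]=1$.

Let $X$ stand for a single strand, with whichever shading is appropriate. For each pair of vertices $u,v$ of $\Gamma$ with $u$ even, choose an orthonormal basis of isometries in $\Hom(v,u\otimes X)$, indexed by the edges from $u$ to $v$. Frobenius reciprocity gives such a basis for the reversed edges. The paths of length $k$ from $u$ to $v$ then form an orthonormal basis of $\Hom(v,u\otimes X^{\otimes k})$, and $k$-boxes act on this space. The reverse of a path $\xi$ is written $\bar\xi$. Since $\|\Gamma\|\leq\delta$, each vertex meets at most $\delta^2$ edges, so all the sums below are finite.

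Number the boundary regions of an $m$-box $x$ cyclically modulo $2m$. An \emph{arc} $I=[i,i+k]$ consists of the $k$ strands between regions $i$ and $i+k$. We write $x_I$ for $x$ regarded as a morphism from the strands of $I$ to the remaining strands. The positive $k$-box $x_I^*x_I$ has trace $\|x\|^2$, and shortening $I$ replaces it by a partial trace.

Let $\ell$ be a loop of length $2m$ on $\Gamma$, with vertices $v_0,\dots,v_{2m}=v_0$ whose parities match the shading of $x$. The arc $I$ cuts $\ell$ into two paths from $v_i$ to $v_{i+k}$. We call them $\xi$ and $\eta$, with $\xi$ the one along $I$. The next lemma is the rotation rule in the graph planar algebra embedding theorem; see \cite{JP11}, and \cite{Che20} for infinite depth.

\begin{lem}\label{loops}
The number $x(\ell)=\sqrt{d_{v_i}d_{v_{i+k}}}\,\langle\eta,x_I\xi\rangle$ does not depend on $I$.
\end{lem}

\begin{proof}
Multiply the isometry attached to each edge from $u$ to $v$ by $(d_u/d_v)^{1/4}$. With this normalization, the trivalent vertex of a reversed edge is a rotation of the adjoint of the original one. Then $x(\ell)$ is the value of the closed diagram in which $x$ is surrounded by a circle, with the segments of the circle labelled by the $v_i$ and the strands of $x$ ending at these trivalent vertices. By sphericality it does not matter where this diagram is cut open.
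\end{proof}

We record three consequences. Summing over all loops which follow a given path $\xi$ along $I$ gives
\begin{equation}\label{marginal}
\sum_{\ell}|x(\ell)|^2=d_{v_i}d_{v_{i+k}}\langle\xi,x_I^*x_I\,\xi\rangle.
\end{equation}
Comparing the two halves of the loop $\xi\bar\xi$ gives, for any box $R$,
\begin{equation}\label{reverse}
\langle\xi,R\xi\rangle=\langle\bar\xi,\overline R\bar\xi\rangle.
\end{equation}
Finally, taking $x$ to be a single strand shows that the cap sends $\xi\bar\xi$ to $\sqrt{d_v/d_u}$ when $\xi$ is an edge from $u$ to $v$, and kills all other paths of length two.

Let $h(v)$ be the depth of $v$, and let $t(\eta)$ be the final vertex of a path $\eta$. For a $k$-box $R$ and a path $\xi$ of length $j\leq k$, define
$$\Phi_\xi(R)=\sum_\eta\frac{d_{t(\eta)}}{d_{t(\xi)}}\,h(t(\eta))\,\langle\xi\eta,R\,\xi\eta\rangle,$$
where $\eta$ runs over the paths of length $k-j$ starting at $t(\xi)$. For positive $R$ this is, up to normalization, the expected final depth of a random continuation of $\xi$.

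An $n$-box couples the continuations at the two ends of $\xi$. For $j\in\{1,2\}$ with $j<n$, we will always write
$$J=[0,j],\qquad I=[0,n],\qquad I'=[n+j,2n+j].$$
The arc $I$ begins with $J$ and the arc $I'$ ends with $J$. Their other ends are only $j$ strands apart.

\begin{lem}\label{coupling}
Let $\xi$ be a path of length $j$ from an even vertex $v_0$ to a vertex $v_j\neq v_0$. For $x\in P_{n,+}$ put
$$B_\xi(x)=\Phi_\xi(x_I^*x_I)-\Phi_{\bar\xi}\bigl(\overline{x_{I'}^*x_{I'}}\bigr).$$
Then
$$|B_\xi(x)|\leq j\,\langle\xi,x_J^*x_J\,\xi\rangle\leq\frac{j\,\|x\|^2}{[j+1]}.$$
\end{lem}

\begin{proof}
Apply \eqref{marginal} to $I$ and to $I'$, using \eqref{reverse} for the latter. We get
$$d_{v_0}d_{v_j}B_\xi(x)=\sum_\ell|x(\ell)|^2\bigl(h(v_n)-h(v_{n+j})\bigr),$$
where the sum is over loops of length $2n$ beginning with $\xi$. We have $|h(v_n)-h(v_{n+j})|\leq j$, so \eqref{marginal} for $J$ gives the first inequality. Since $j<n$, the positive box $x_J^*x_J$ lies in Temperley--Lieb. Since $v_0\neq v_j$, the path $\xi$ is in the range of $\jw j$. Hence $\langle\xi,x_J^*x_J\xi\rangle=\Tr(x_J^*x_J\jw j)/[j+1]$, which is at most $\|x\|^2/[j+1]$.
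\end{proof}

To use this we need to know $\Phi_\xi$ on Jones--Wenzl projections. Call a function $G$ on the vertices an \emph{$s$-average} if each $G(v)$ is a convex combination of values of $h$ at vertices within distance $s$ of $v$. In that case $|G-h|\leq s$. The basic example is
$$A_s(v)=\sum_w\frac{d_w\dim\Hom(w,v\otimes\jw s)}{d_v\,[s+1]}\,h(w).$$
Put $K_0=0$, and for $k\geq1$ put
$$K_k=\frac1{[k]}\left([k]^2A_{k-1}+[k-2]^2A_{k-3}+\cdots\right),$$
where the sum ends with $A_1$ or $A_0$. Thus $K_k$ is a $(k-1)$-average multiplied by a constant which is at least $[k]$.

\begin{lem}\label{wenzl}
If $\xi$ is an edge from $u$ to $v$, then
$$\Phi_\xi(1\otimes\jw{k-1})=[k]A_{k-1}(v),\qquad
\Phi_\xi(\jw k)=K_k(v)-\frac{[k-1]}{[k]}K_{k-1}(u).$$
If $\xi$ is a path of length two from $v_0$ to $v_2$, and $R$ is either $1\otimes\jw{n-1}$ or $\jw n$, then
$$\Phi_\xi(R)-\Phi_{\bar\xi}(R)=K_{n-1}(v_2)-K_{n-1}(v_0).$$
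\end{lem}

\begin{proof}
The first formula holds because the rank of $\jw{k-1}$ on the paths from $v$ to $w$ is $\dim\Hom(w,v\otimes\jw{k-1})$. For the second, put $g=1\otimes\jw{k-1}$ and use Wenzl's relation \cite{Wen87},
$$\jw k=g-\frac{[k-1]}{[k]}\,gE_1g.$$
Compress $E_1$ to the paths of the form $\xi\eta$. The result is $d_v/d_u$ times the projection onto those $\eta$ which begin with $\bar\xi$. The sum over the paths $\eta$ with a given endpoint is a trace, so cyclicity gives $\Phi_\xi(gE_1g)=\Phi_{\bar\xi}(\jw{k-1})$. Therefore
$$[k]\,\Phi_\xi(\jw k)=[k]^2A_{k-1}(v)-[k-1]\,\Phi_{\bar\xi}(\jw{k-1}),$$
and the second formula follows by induction on $k$.

Now let $\xi=\xi_1\xi_2$ have middle vertex $v_1$, and take $k=n$. We have
$$\Phi_\xi(g)=\Phi_{\xi_2}(\jw{n-1})=K_{n-1}(v_2)-\frac{[n-2]}{[n-1]}K_{n-2}(v_1).$$
The last term is unchanged when $\xi$ is reversed, which proves the claim for $R=g$. Writing $E_1$ as a cup times a cap gives
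$$\Phi_\xi(gE_1g)=\frac{d_{v_1}}{d_{v_0}d_{v_2}}\sum_{\eta,\eta'}d_{t(\eta)}\,h(t(\eta))\,\bigl|\langle\bar\xi_1\eta',\jw{n-1}\xi_2\eta\rangle\bigr|^2,$$
where $\eta$ and $\eta'$ are paths of length $n-2$, starting at $v_2$ and $v_0$, with a common endpoint. This is also unchanged when $\xi$ is reversed, because $\jw{n-1}$ is self-adjoint. The claim for $R=\jw n$ now follows from Wenzl's relation.
\end{proof}

Theorems \ref{one} and \ref{leaf} both end with the following observation.

\begin{lem}\label{myers}
Let $n\geq3$ and $0<\varepsilon\leq1$. Suppose that
$$K_{n-1}(v_2)-K_{n-1}(v_0)\leq2(1-\varepsilon)[n-1]$$
whenever $v_0$ and $v_2$ are even vertices at distance two. Then $\depth(\Gamma)\leq2(n-2)/\varepsilon+1$.
\end{lem}

\begin{proof}
Write $K_{n-1}=cG$, where $G$ is an $(n-2)$-average and $c\geq[n-1]$. Then $G(v_2)-G(v_0)\leq2(1-\varepsilon)$. Sum this along a shortest path from the root to a vertex of even depth $L$. Since $|G-h|\leq n-2$, we get $L-2(n-2)\leq(1-\varepsilon)L$, so $L\leq2(n-2)/\varepsilon$.
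\end{proof}

\section{Proof of Theorem \ref{leaf}}\label{sec:leaf}

We begin with the $1$-valent case, because there the coupling comes ready made: the projection onto a $1$-valent vertex becomes a multiple of a unitary after one click in either direction.

Let $\gamma$ be the $1$-valent vertex. Then $\gamma\otimes X\cong\jw{n-1}$, so $\delta d_\gamma=[n]$. Write the corresponding projection in $P_{n,-}$ as $ss^*$, where $s$ is an isometry from $\gamma$ into $\jw n$. Bending the last strand of $s$ gives a nonzero morphism $\gamma\otimes X\to\jw{n-1}$, and bending the first strand gives a nonzero morphism $X\otimes\gamma\to\jw{n-1}$. In both cases the target is simple and has the same dimension as the source, so both morphisms are multiples of unitaries. Rotating $ss^*$ by one click gives one of the two composites
$$X\otimes\jw{n-1}\to X\otimes\gamma\otimes X\to\jw{n-1}\otimes X,$$
$$\jw{n-1}\otimes X\to X\otimes\gamma\otimes X\to X\otimes\jw{n-1},$$
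according to the direction. Each is built from these two morphisms and their adjoints, and so is a multiple of a unitary.

Take $j=2$. Let $x\in P_{n,+}$ be the unit vector for which $x_{[1,n+1]}$ is a positive multiple of $ss^*$. Up to scalars, $x_I$ is the first composite above and $x_{I'}$ is the $180$ degree rotation of the second. Hence
$$x_I^*x_I=\overline{x_{I'}^*x_{I'}}=\frac{1\otimes\jw{n-1}}{\delta[n]},$$
and taking a partial trace gives $x_J^*x_J=\delta^{-2}\cdot1$. If $v_0$ and $v_2$ are even vertices at distance two, then Lemmas \ref{coupling} and \ref{wenzl} give
$$K_{n-1}(v_2)-K_{n-1}(v_0)\leq\frac{2[n]}{\delta}.$$
Since $n\geq3$, we have
$$\frac{\delta[n-1]}{[n]}=1+\frac{[n-2]}{[n]}\geq1+\frac1{[3]}=\frac{\delta^2}{\delta^2-1}.$$
So Lemma \ref{myers} applies with $\varepsilon=\delta^{-2}$, which proves the theorem.

\section{Proofs of Theorems \ref{both} and \ref{one}}

In general no single $n$-box is close to being unitary across both $I$ and $I'$. We therefore sum over an orthonormal basis of low weight vectors, for which the total error is measured by the imbalance. We then cancel this error exactly by adding small Temperley--Lieb terms to the basis vectors.

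Let $W$ be the orthogonal complement of Temperley--Lieb in $P_{n,+}$, and let $S_1,\dots,S_a$ be an orthonormal basis of it. Every cap kills $W$, because $P_{n-1,\pm}=TL_{n-1,\pm}$. Let $T$ and $T'$ be the unit vectors with
$$T_I=\frac{\jw n}{\sqrt{[n+1]}},\qquad T'_{I'}=\frac{\jw n}{\sqrt{[n+1]}}.$$
The number $c=|\langle T,T'\rangle|$ is the absolute value of the coefficient in $\jw n$ of the identity diagram rotated by $j$ clicks. The recursion for these coefficients \cite{Mor15} shows that it is $[j]/[n]$ times the corresponding number for $n-1$ and $j-1$. Therefore
\begin{equation}\label{angle}
c=\frac1{[n]}\leq\frac1\delta\quad(j=1),\qquad c=\frac{[2]}{[n][n-1]}\leq\frac1{\delta^2-1}\quad(j=2).
\end{equation}

The box $x_I$ lies in $P_{n,+}$, while $x_{I'}$ lies in $P_{n,+}$ or $P_{n,-}$ according as $n+j$ is even or odd. Let $b=b(\Gamma)$, and let $b'$ be the imbalance of the graph belonging to the shading of $I'$. When $n$ is odd, duality matches the vertices of $\Gamma$ and $\Gamma'$ at depth $n$, so that $b(\Gamma)=b(\Gamma')$. Thus for every $n$ we have $b'=b(\Gamma')$ if $j=1$, and $b'=b(\Gamma)$ if $j=2$.

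\begin{prop}\label{correct}
There are $t_1,\dots,t_a$ in the span of $T$ and $T'$ such that the boxes $x_i=S_i+t_i$ satisfy
\begin{equation}\label{cancel}
\sum_i(x_i)_I^*(x_i)_I=\frac{a\,\jw n}{[n+1]}+\sum_i(t_i)_I^*(t_i)_I,
\end{equation}
and the same equation holds for $I'$. Moreover
$$\sum_i|\langle t_i,T\rangle|^2=\frac{ab}4,\qquad\sum_i|\langle t_i,T'\rangle|^2=\frac{ab'}4,\qquad\sum_i\|t_i\|^2\leq\frac{a(b+b')}{4(1-c)}.$$
\end{prop}

\begin{proof}
We identify $x$ with $x_I$. The algebra $\jw nP_{n,+}\jw n=\mathbb C\jw n\oplus W$ is the direct sum of matrix algebras of sizes $m_Y$, whose minimal projections have traces $d_Y$. Let $z_Y$ be its minimal central projections. The sum $\sum y^*y$ over an orthonormal basis of this algebra is independent of the basis, and using matrix units we find that it equals $\sum_Y(m_Y/d_Y)z_Y$. Removing the term $y=T$ gives
$$\sum_iS_i^*S_i=\frac{a\,\jw n}{[n+1]}+w,\qquad\text{where}\qquad w=\sum_Y\frac{m_Y}{d_Y}z_Y-\frac{(a+1)\jw n}{[n+1]}.$$
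The box $w$ is self-adjoint and has trace zero, so it lies in $W$. Also
$$\|w\|^2=\sum_Y\frac{m_Y^3}{d_Y}-\frac{(a+1)^2}{[n+1]}=\frac{ab}{[n+1]}.$$

If $t$ is in Temperley--Lieb and $S\in W$, then
$$t^*S=t^*\jw nS=\frac{\langle t,T\rangle}{\sqrt{[n+1]}}\,S.$$
So if we require
$$\langle t_i,T\rangle=-\tfrac12\sqrt{[n+1]}\,\langle S_i,w\rangle,$$
then $\sum_it_i^*S_i=-w/2$. Adding the adjoint of this equation gives \eqref{cancel}, and we also get $\sum_i|\langle t_i,T\rangle|^2=[n+1]\|w\|^2/4=ab/4$.

Rotation is unitary and preserves the complement of Temperley--Lieb, so the same argument applies to $I'$ and prescribes $\langle t_i,T'\rangle$. The Gram matrix of $T$ and $T'$ has least eigenvalue $1-c>0$. Hence there is a unique $t_i$ in their span with the two prescribed inner products, and
$$(1-c)\|t_i\|^2\leq|\langle t_i,T\rangle|^2+|\langle t_i,T'\rangle|^2.\qedhere$$
\end{proof}

In what follows we write $\nu=\frac1a\sum_i\|t_i\|^2$, so that $\sum_i\|x_i\|^2=a(1+\nu)$.

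\begin{proof}[Proof of Theorem \ref{one}]
Take $j=2$, so that $b'=b$. By Proposition \ref{correct} and \eqref{angle},
$$2\nu\leq\frac b{1-c}\leq\frac{\beta}{\delta^2-2}.$$
Let $\xi$ be a path of length two between distinct even vertices $v_0$ and $v_2$. By \eqref{cancel} and Lemma \ref{wenzl},
$$\frac a{[n+1]}\bigl(K_{n-1}(v_2)-K_{n-1}(v_0)\bigr)=\sum_iB_\xi(x_i)-\sum_iB_\xi(t_i).$$
By Lemma \ref{coupling} the right side is at most $2a(1+2\nu)/[3]$. Since $n\geq3$ we have $[n+1]/[n-1]\leq[4]/[2]=\delta^2-2$. Therefore
$$K_{n-1}(v_2)-K_{n-1}(v_0)\leq2[n-1]\,\frac{(\delta^2-2)(1+2\nu)}{\delta^2-1}\leq2[n-1]\left(1-\frac{1-\beta}{\delta^2-1}\right).$$
Now apply Lemma \ref{myers}.
\end{proof}

To reach the sharp threshold we compute the contribution of the $t_i$ instead of estimating it.

\begin{proof}[Proof of Theorem \ref{both}]
Take $j=1$, and put
$$R=\frac1{a(1+\nu)}\sum_i(x_i)_I^*(x_i)_I,\qquad R'=\frac1{a(1+\nu)}\sum_i\overline{(x_i)_{I'}^*(x_i)_{I'}}.$$
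These are positive boxes of trace one, and they lie in Temperley--Lieb by \eqref{cancel}. Both $T$ and $T'$ are killed by caps inside the arcs $[1,n]$ and $[n+1,2n]$, so $R$ and $R'$ are supported under $1\otimes\jw{n-1}$. In Temperley--Lieb this projection is the sum of two inequivalent minimal projections, namely $\jw n$ and a projection $e$ of trace $[n-1]$. So there are real numbers $\theta,\theta'\leq1$ with
$$R=\theta\,\frac{\jw n}{[n+1]}+(1-\theta)\,\frac{1\otimes\jw{n-1}}{\delta[n]},$$
and likewise for $R'$ and $\theta'$.

We first bound $\theta+\theta'$ from below. Since $\Tr(\jw n(t_i)_I^*(t_i)_I)=|\langle t_i,T\rangle|^2$, computing $\Tr(eR)$ in two ways gives
$$(1-\theta)\frac{[n-1]}{\delta[n]}=\frac{\nu-b/4}{1+\nu},$$
and likewise for $\theta'$ and $b'$. Put $\omega=(b+b')/4=2\beta/(\delta(\delta+2))$. We have $[n]\leq\delta[n-1]$, and $\nu\leq\omega\delta/(\delta-1)$ by Proposition \ref{correct} and \eqref{angle}. As $(2\nu-\omega)/(1+\nu)$ increases with $\nu$,
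$$2-\theta-\theta'\leq\delta^2\,\frac{2\nu-\omega}{1+\nu}\leq\frac{\delta^2(\delta+1)\,\omega}{\delta-1+\omega\delta}=\frac{2\beta(\delta^2+\delta)}{\delta^2+\delta-2+2\beta}.$$
Rearranging and using $\beta<1$, we obtain
\begin{equation}\label{theta}
\theta+\theta'\geq2(1-\beta)\,\frac{\delta^2+\delta-2}{\delta^2+\delta}>0.
\end{equation}
In particular $|\theta|,|\theta'|\leq1$.

Next let $\xi$ be an edge from $u$ to $v$. By Lemma \ref{wenzl},
$$\frac{\delta\,\Phi_\xi(\jw n)}{[n+1]}=\frac{\delta}{[n+1]}K_n(v)-\frac{\delta[n-1]}{[n][n+1]}K_{n-1}(u).$$
Expand the right side in terms of the $A_s$. The coefficient of $A_{n-1}(v)$ is $\delta[n]/[n+1]$, which is greater than $1$. The sum of all the coefficients, with their signs, is $1$. To see this, replace $h$ by the constant function $1$: Lemma \ref{wenzl} remains valid, and $\delta\Phi_\xi$ becomes $\Tr$ by \eqref{marginal}. So there are $(n-1)$-averages $G_1$ and $G_2$ and a constant $\mu$, all independent of $\xi$, such that
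$$\frac{\delta\,\Phi_\xi(\jw n)}{[n+1]}=A_{n-1}(v)+\mu\bigl(G_1(v)-G_2(u)\bigr),$$
where
$$\mu\geq\frac{\delta[n-1]^2}{[n][n+1]}\geq\frac{[n-1]}{[n+1]}\geq\frac1{\delta^2-1}.$$
Together with the first formula of Lemma \ref{wenzl}, this gives
\begin{align*}
\delta\,\Phi_\xi(R)&=A_{n-1}(v)+\theta\mu\bigl(G_1(v)-G_2(u)\bigr),\\
\delta\,\Phi_{\bar\xi}(R')&=A_{n-1}(u)+\theta'\mu\bigl(G_1(u)-G_2(v)\bigr)
\end{align*}
whenever $u$ is even.

Define a function $F$ on the vertices by
$$F=\begin{cases}A_{n-1}+\theta\mu G_1+\theta'\mu G_2&\text{on odd vertices,}\\ A_{n-1}+\theta'\mu G_1+\theta\mu G_2&\text{on even vertices.}\end{cases}$$
Then $F(v)-F(u)=\delta\Phi_\xi(R)-\delta\Phi_{\bar\xi}(R')$. Summing Lemma \ref{coupling} over the $x_i$ shows that $|F(v)-F(u)|\leq1$ for every edge. On the other hand
$$\bigl|F-(1+\mu(\theta+\theta'))\,h\bigr|\leq(n-1)(1+2\mu).$$
Comparing the values of $F$ at the root and at a vertex of depth $L$, we get
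$$\mu(\theta+\theta')L\leq2(n-1)(1+2\mu).$$
By \eqref{theta} and the bound on $\mu$,
$$L\leq\frac{(n-1)(\delta^2+1)}{1-\beta}\cdot\frac{\delta^2+\delta}{\delta^2+\delta-2}\leq\frac{(n-1)(\delta^2+4)}{1-\beta},$$
where the last step uses $\delta\geq2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weeds}]
Duality matches the odd vertices of the two graphs, so their depths differ by at most one. In case (1), apply Theorem \ref{leaf} to the subfactor or to its dual. Case (2) is contained in case (1), because Ocneanu's obstruction forces one of the graphs to have a $1$-valent vertex at depth $n$ \cite[\S3.2]{MPPS12}.

In case (3) the space $W$ is $1$-dimensional. The $180$ degree rotation acts on it by $-1$ exactly when it exchanges the two vertices at depth $n$. This rotation commutes with the one-click rotation, so the two vertices of $\Gamma'$ at depth $n$ are also dual to each other. Hence $b(\Gamma)=b(\Gamma')=0$, and Theorem \ref{both} applies.

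In every case the depth is bounded in terms of $n$ and $D$. Each vertex meets at most $D$ edges, so only finitely many graphs are possible.
\end{proof}

\begin{rem}
In the situation of Theorem \ref{snyder} with $n\geq4$, there is a second route to finite depth. That theorem gives $b(\Gamma)\leq4/([4][6])$, and so
$$(\delta^2-1)\,b(\Gamma)\leq\frac4{\delta^2(\delta^2-2)(\delta^2-3)}\leq\frac12.$$
Thus Theorem \ref{one} applies as well.
\end{rem}

\begin{rem}
The following examples show how much room is left in the theorems. The first two are the subfactors attached to representations of compact groups \cite{Was88}, and have infinite depth.
\begin{enumerate}
\item The vector representation of $O(N)$ has $\delta=N$ and $n=2$. On both graphs the dimensions at depth $2$ are $(N-1)(N+2)/2$ and $N(N-1)/2$. So both imbalances are $4/(N(N+2))$, and $\beta=1$ in Theorem \ref{both}.
\item The vector representation of $SU(N)$, for $N\geq3$, has $\delta=N$ and $n=3$. The dimensions at depth $3$ are $N(N-1)(N+2)/2$ and $N(N+1)(N-2)/2$, so $\beta=4N^2/(N^2-4)$ in Theorem \ref{one}. The threshold there cannot be raised by more than a factor of $4$.
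\item The subfactor $S_{N-1}\subset S_N$, for $N\geq4$, has index $N$ and $n=4$, and its dual graph has a $1$-valent vertex at depth $4$. The sign representation lies at depth $2N-2$, while Theorem \ref{leaf} gives the bound $4N+1$.
\item The free composition \cite{BJ97} of the index $2$ subfactor with an $A_\infty$ subfactor of index $y\geq4$ has $n=2$ and infinite depth. One of its graphs has a $1$-valent vertex at depth $2$. The other has dimensions $y-1$ and $y$ there, so $(\delta^2-1)b=(2y-1)/(y(y-1))<1$. Thus Theorems \ref{one} and \ref{leaf} both fail for $n=2$.
\end{enumerate}
\end{rem}

\end{document}
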